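\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbf P}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

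\title[Thermalization on the kinetic timescale]{Thermalization on the kinetic timescale for point-vortex type systems with streaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a tagged particle in a mean-field system of point-vortex type at equilibrium, in which every particle streams with its own constant drift velocity. The dynamics is deterministic and all particles interact. When the density $N$ and the size of the periodic box tend to infinity, at arbitrary relative rates, we prove that the tagged trajectory converges on the timescale $t\sim N$ to the diffusion predicted by Lenard--Balescu theory, including collective screening. The result holds for all kinetic times and in every dimension $d\ge2$. It establishes the thermalization conjecture of Duerinckx and Jabin for this class of systems in a large box, and an example shows that the conjecture can fail in a fixed box. The main tool is a positive commutator estimate for the untruncated BBGKY hierarchy.
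\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
In a mean-field system at equilibrium, the fluctuations of the background should make a tagged particle relax after a time proportional to the particle density $N$, according to a Fokker--Planck equation with screened coefficients. This is the prediction of Lenard--Balescu theory for plasmas and of Chavanis' theory for point vortices~\cite{Ch01,Ch12}. Duerinckx and Jabin~\cite[Conjecture~1(i)]{DJ} conjectured that it holds for any conservative long-range system with trivial mean-field evolution whose linearized mean-field operators have absolutely continuous spectrum near $0$, off their kernel. For axisymmetric vortices they identified the Fokker--Planck operator on times $t\ll N^{1/20}$. They left open the timescale $t\sim N$, on which relaxation actually takes place, because old correlations might come back as echoes.

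We reach this timescale for point-vortex type systems in which the continuous spectrum is produced by \emph{streaming}: each particle has a constant drift velocity, and these velocities have a continuous distribution. The outcome depends on the volume.
\begin{enumerate}[---]
\item \emph{Large box: thermalization.}\\
If the size of the box diverges, however slowly, the tagged trajectory converges to the predicted diffusion for all kinetic times. No noise is added, the hierarchy is not truncated, and the background particles are displaced as much as the tagged one.
\smallskip\item \emph{Fixed box: no Fokker--Planck equation in general.}\\
In an explicit example satisfying the spectral condition, the limit on the timescale $t\sim N$ exists but is not a diffusion.
\end{enumerate}
Our class of systems has one essential restriction: the interaction changes the positions of the particles but not their drift velocities. It therefore contains neither the sheared axisymmetric vortices of~\cite[Theorem~1.1]{DJ} nor Newtonian particles. We do not settle the conjecture for those systems; see Section~\ref{sec:compar}.

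\subsection{Formal BBGKY analysis}
We first describe the proof informally. Normalize the correlation $F_n$ between the tagged particle and $n$ background particles so that $\sum_n\|F_n\|^2$ is conserved. The generator of the BBGKY hierarchy then reads
\[\Lc=\Lc_0+\Tc+N^{-\frac12}(\Sc-\Sc^*)+N^{-1}\Bc.\]
Here $\Lc_0$ is free streaming, $\Tc$ is the collective term, $\Sc$ adds a particle to a correlation, $\Sc^*$ removes one, and $\Bc$ is the interaction among the particles already present. The usual formal derivation discards $F_2$. This cannot be expected to be accurate in norm: every particle in a correlation recruits new ones at a rate of order $1/N$, so that all the $F_n$ should be of order one when $t\sim N$. We approximate the whole sequence instead, in three steps.
\begin{enumerate}[---]
\item \emph{A flux estimate.} A particle enters or leaves a correlation only through its velocity average. A positive commutator argument shows that these averages are $O(N^{-1/2})$ in time mean, for \emph{every} $\Ld^2$ solution of the full hierarchy. A source term of size $o(N^{-1/2})$ that is constant in one velocity variable is thus negligible on the kinetic timescale, whereas unitarity alone would require $o(N^{-1})$.
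\smallskip\item \emph{Absence of echoes.} We build an approximate solution as a sum over trees with at most $n_0$ background particles. Only the youngest particle of a tree has a significant velocity average, and removing it produces the Fokker--Planck operator.
\smallskip\item \emph{Non-explosion.} Each branching costs a derivative. An energy inequality with constants independent of the number of particles shows that trees of size $n_0$ are nevertheless small in strong norms as $n_0\uparrow\infty$. The flux estimate then controls the error made by stopping at $n_0$.
\end{enumerate}

\subsection{Point-vortex type systems with streaming}
Let $d\ge2$, $m\ge0$, $L\ge1$, and $\T_L^d=(\R/L\Z)^d$. A particle has a position $\xi=(x,y)\in\T^d_L\times\R^m$ and a drift velocity $v\in\R^d$. Let $K=(K^x,K^y)$ be a real Schwartz vector field on $\R^{d+m}$ such that
\begin{equation}\label{eq:K}
\Div K=0,\qquad K(-\xi)=-K(\xi),\qquad y\cdot K^y(x,y)=0,\qquad\int_{\R^d}K(x,y)\,dx=0.
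\end{equation}
For $m=0$ the last two conditions are automatic. Denoting by $K_L$ the periodization of $K$ in $x$, we consider the dynamics
\begin{equation}\label{eq:dyn}
\partial_t\xi_i=(v_i,0)+\tfrac1N\sum_{j\ne i}K_L(\xi_i-\xi_j),\qquad\partial_tv_i=0.
\end{equation}
In the variables $z=(\xi,v)$, these are identical particles with an odd incompressible interaction, placed in a linear shear flow. There are two main examples.
\begin{enumerate}[(a)]
\item $d=2$, $m=0$, and $K=-\nabla^\bot W$ with $W$ even. This is the Hamiltonian system of planar vortex blobs, each subject to its own linear external potential.
\item $m=2$ and $K=(0,-\nabla_y^\bot W)$, where $W$ is radial in $y$, and even with zero mean in $x$. These are planar vortices with a Gaussian equilibrium, as in the degenerate case of~\cite{DJ}, which in addition stream in $d$ transverse directions.
\end{enumerate}

The flow preserves the Lebesgue measure and, by~\eqref{eq:K}, the angular impulse $\sum_i|y_i|^2$. For $\beta>0$ let $\gamma(y)=(\frac\beta{2\pi})^{m/2}e^{-\beta|y|^2/2}$. Let $\mu$ be a positive probability density on $\R^d$ such that $\sqrt\mu$ is a Schwartz function, for instance a Maxwellian. The Poisson process with intensity
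\[N\nu,\qquad d\nu(z):=dx\,\gamma(y)dy\,\mu(v)dv,\]
is then a grand-canonical equilibrium, and we take it as the initial background. We add a tagged particle, labeled $0$, with a given drift $v_0$. Its position is followed in the covering space $\R^{d+m}$ and has initially a probability density $f^\circ$, independently of the background. Its mean-field motion is the translation at velocity $v_0$, so we study
\[X_{N,L}(\tau):=\xi_0(N\tau)-(N\tau v_0,0).\]

\subsection{Main results}
Set $\hat K(k,y)=\int e^{-ik\cdot x}K(x,y)dx$. For $k\ne0$, define the bare vertex $\kappa$, the collective operator $T(k)$ on $\Ld^2(\gamma)$, and the response function $g$ by
\begin{align*}
\kappa(k,y)&:=\hat K(-k,y-\cdot)\in\Ld^2(\gamma)^{d+m},\\
(T(k)h)(y')&:=\beta\int_{\R^m}y\cdot\hat K^y(-k,y-y')\,h(y)\,\gamma(y)\,dy,\\
g(k,v)&:=\int_0^\infty\Big(\int_{\R^d}e^{itk\cdot(v'-v)}\mu(v')\,dv'\Big)dt.
\end{align*}
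Note that $\Re g=\pi\int\delta(k\cdot(v-v'))\mu(v')dv'>0$. The dielectric operator $1-gT$ is invertible for small $\beta$. The screened vertex and the Lenard--Balescu matrix are
\begin{equation}\label{eq:A}
\tilde\kappa(k,v,y):=(1-g(k,v)T(k))^{-1}\kappa(k,y),\qquad
A_{ab}(v,y):=\int_{\R^d}g\,\la\kappa_a,\tilde\kappa_b\ra_{\Ld^2(\gamma)}\frac{dk}{(2\pi)^d}.
\end{equation}
Scalar products are antilinear in the first argument. If $m=0$, then $\Ld^2(\gamma)=\mathbb C$ and $T=0$, and $\beta$ plays no role.

\subsubsection{Large box}
Our main result is an invariance principle.

\begin{theor}\label{th:main}
There is $\beta_0>0$, depending only on $K$ and $\mu$, such that the following holds for all $\beta\le\beta_0$, $v_0\in\R^d$, and probability densities $f^\circ$. As $N\uparrow\infty$ and $L\uparrow\infty$, with no relation between them, $X_{N,L}$ converges in law in $C(\R^+;\R^{d+m})$ to the diffusion with initial density $f^\circ$ and generator $\gamma^{-1}\Div(\gamma A(v_0,\cdot)\nabla)$. In particular, for all $\tau\ge0$, the law of $X_{N,L}(\tau)$ converges weakly to the solution $f(\tau)$ of
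\begin{equation}\label{eq:FP}
\partial_\tau f=\Div\big(A(v_0,\cdot)^T(\nabla-\nabla\log\gamma)f\big),\qquad f|_{\tau=0}=f^\circ.
\end{equation}
The matrix $A$ is real, and $e\cdot Ae>0$ for every $e\in\R^{d+m}$ with $e\cdot K\not\equiv0$.
\end{theor}

In example~(a), the tagged vortex thus converges to a Brownian motion with covariance $2A\tau$, where
\[A=\pi\iint(k^\bot\otimes k^\bot)\,|\hat W(k)|^2\,\delta(k\cdot(v_0-v))\,\mu(v)\,dv\,\frac{dk}{(2\pi)^2}.\]
In example~(b), equation~\eqref{eq:FP} contains friction and screening, and describes relaxation to the Gaussian. For the particle system this relaxation persists, in time average, on all longer timescales.

\begin{cor}\label{cor:relax}
In the setting of Theorem~\ref{th:main}, assume that $m\ge1$ and that the components of $K^y$ are linearly independent. If $N$, $L$, and $t_*/N$ tend to infinity, then for all $\chi\in C_b(\R^m)$,
\[\frac1{t_*}\int_0^{t_*}\Big|\E[\chi(y_0(t))]-\int\chi\gamma\Big|^2dt\to0.\]
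\end{cor}

\subsubsection{Fixed box}
The condition $L\uparrow\infty$ cannot be removed.

\begin{prop}\label{prop:fixed}
Let $d=2$, $m=0$, $L=2\pi$, $v_0=0$, and choose $K$ with $K_L(x)=(0,\sin x^1)$. Set $\varrho=4\pi^2\int\mu(0,s)ds$. Then for all $p\in\R$ and $\tau>0$, the second coordinate of $X_{N,L}$ satisfies
\[\lim_{N\uparrow\infty}\E\big[e^{ip(X^2_{N,L}(\tau)-X^2_{N,L}(0))}\big]=e^{-\varrho H(p\tau)/\tau},\]
where $H(s)=\frac\pi2s^2-\frac\pi{48}s^4+O(s^6)$ as $s\to0$. The limit laws are not Gaussian and do not form a convolution semigroup.
\end{prop}

In this example the linearized mean-field operators are $\sum_jv_j\cdot\nabla_{x_j}$, with purely absolutely continuous spectrum off their kernel. The spectral condition of~\cite[Conjecture~1(i)]{DJ} is therefore not sufficient by itself for a Fokker--Planck limit.

\subsection{Comparison to previous work}\label{sec:compar}
The onset of thermalization on short timescales was proved by Duerinckx and Saint-Raymond~\cite{DSR} for Newtonian particles and in~\cite{DJ} for vortices. Two recent works reach $t\sim N$ for simplified Newtonian models. Duerinckx and Le Bihan~\cite{DLB} treat a hierarchy truncated at a fixed order, in infinite volume, with an added velocity diffusion and in a dimension that grows with the order of truncation. Bodineau and Le Bris~\cite{BLB} treat a background whose particles do not interact with each other, in dimension $d\ge4$. Both obtain the unscreened Landau coefficients. We know of no published derivation at $t\sim N$ for a noiseless classical mean-field system in which all particles interact.

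These two results are not special cases of ours. In Newtonian dynamics, and for sheared vortices, the interaction changes the variable that determines the streaming frequency. The operator $\Sc$ then differentiates the phases $e^{itk\cdot v}$, and the trees are expected to grow on the timescale $N^{1/3}$ instead of $N$. Our non-explosion estimate has no counterpart in that situation. In this respect~\eqref{eq:dyn} is closer to weakly nonlinear wave systems~\cite{LS,DH}. Example~(a) can also be seen as a self-consistent version of the problem of Kesten and Papanicolaou~\cite{KP}, where a drifting tracer moves in a prescribed weak random field.

Several ingredients are borrowed. The use of equilibrium $\Ld^2$ bounds on correlations comes from~\cite{BGSR,DSR,DJ}. Renormalized propagators appear in~\cite{EY,LS,DLB}, and contour deformation in velocity is used in~\cite{DLB}. The flux estimate follows the commutator approach to smoothing estimates~\cite{Kato}, with a second-quantized multiplier as in the spectral theory of quantum fields~\cite{HS}. We use it to control the remainder of a finite expansion, which avoids diagrams of order growing with $N$.

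\section{Rigorous BBGKY analysis}
A Galilean change of frame translates $\mu$ and reduces us to $v_0=0$, which we assume from now on. Our smallness conditions on $\beta$ will be invariant under this translation. We set
\[\e:=N^{-\frac12},\qquad\lambda:=N^{-1},\qquad\Lambda:=\tfrac{2\pi}L\Z^d\setminus\{0\}.\]
Constants in $\lesssim$ never depend on $N$ or $L$, and $M$ denotes an exponent that can be taken arbitrarily large.

\subsection{BBGKY hierarchy}
Let $\Pm$ be the product of the measure $dx_0\,\gamma(y_0)dy_0$ on $\R^{d+m}$ and of the law of the background $\omega=\sum_j\delta_{z_j}$. This $\sigma$-finite measure is invariant, so composition with the flow defines a unitary group $e^{t\Lc}$ on $\Ld^2(\Pm)$. Let $\Cc$ be the set of functions that vanish except for finitely many particle numbers, and are smooth and compactly supported for each of them. It is dense and invariant under the flow, hence is a core for $\Lc$.

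Let $\Hc_n:=\Ld^2(dx_0\,\gamma\,dy_0\otimes\nu^{\otimes n})$, and let $\Sym$ be the projection onto functions symmetric in $z_1,\ldots,z_n$. Define
\[\mathsf b_zF(\xi_0,\omega):=\sqrt NF(\xi_0,\omega+\delta_z),\qquad\mathsf a_z:=\mathsf b_z-\sqrt N,\qquad F_n:=\tfrac1{\sqrt{n!}}\E_\omega[\mathsf a_{z_1}\cdots\mathsf a_{z_n}F].\]
By the Poisson chaos expansion~\cite[Chapter~18]{LP}, the map $F\mapsto(F_n)_{n\ge0}$ is unitary from $\Ld^2(\Pm)$ onto $\bigoplus_n\Sym\Hc_n$. We identify the two spaces, so that $(\mathsf a_zF)_n=\sqrt{n+1}F_{n+1}(\cdot,z)$. The $F_n$ are the grand-canonical version of the rescaled correlation functions of~\cite{DJ}.

Let $D_j:=-i\nabla_{x_j}$, and let $\Pi_j$ be the average over $v_j$ with respect to $\mu$. A symbol $a(k,v,y)\in\Ld^2(\gamma)^{d+m}$ is called \emph{admissible} if
\[\|\partial_y^\alpha a(k,v,y)\|_{H^s(\gamma)}\lesssim_{\alpha,s,M}\la k\ra^{-M}\la y\ra^{-M}\qquad\text{for all $\alpha,s,M$}.\]
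To such a symbol we associate the kernel
\[K[a](v;\xi,\xi'):=L^{-d}\sum_{k\in\Lambda}e^{ik\cdot(x'-x)}a(k,v,y)(y'),\]
and the following operators from $\Hc_n$ to $\Hc_{n+1}$, where $\nabla_i=\nabla_{\xi_i}$,
\[C_i[a]:=K[a](v_i;\xi_i,\xi_{n+1})\cdot\nabla_i,\qquad C[a]:=\sum_{i=0}^nC_i[a],\qquad\Sc[a]:=\sqrt{n+1}\,\Sym C[a].\]
Since $\hat K(0,\cdot)=0$, the symbol $|k|^{-1}\kappa$ is admissible and $K[\kappa]=K_L(\xi-\xi')$.

\begin{lem}[BBGKY hierarchy]\label{lem:hier}
On $\Cc$ we have
\begin{equation}\label{eq:hier}
\Lc=\Lc_0+\Tc+\e(\Sc-\Sc^*)+\lambda\Bc,
\end{equation}
where $\Sc=\Sc[\kappa]$, and where $\Lc_0,\Tc,\Bc$ are the skew-symmetric operators given on $\Hc_n$ by
\[\Lc_0=\sum_{j=1}^nv_j\cdot\nabla_{x_j},\qquad\Tc=\sum_{j=1}^nT(D_j)\Pi_j,\qquad\Bc=\sum_{0\le i\ne j\le n}K_L(\xi_i-\xi_j)\cdot\nabla_i.\]
Moreover, any finite sequence of symmetric kernels with $F_n,\nabla_iF_n,\Lc_0F_n\in\Hc_n$ belongs to the domain of $\Lc$, and~\eqref{eq:hier} holds for it.
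\end{lem}

\begin{proof}
For $F,G\in\Cc$, the Mecke formula~\cite[Chapter~4]{LP} gives
\begin{align*}
\la G,\Lc F\ra&=\int\la\mathsf b_zG,v\cdot\nabla_x\mathsf b_zF\ra\,d\nu
+\lambda\int\la\mathsf b_zG,K_L(\xi_0-\xi)\cdot(\nabla_0-\nabla_\xi)\mathsf b_zF\ra\,d\nu\\
&\quad+\lambda\iint\la\mathsf b_z\mathsf b_{z'}G,K_L(\xi-\xi')\cdot\nabla_\xi\mathsf b_z\mathsf b_{z'}F\ra\,d\nu\,d\nu.
\end{align*}
We insert $\mathsf b=\mathsf a+\sqrt N$ and expand. By~\eqref{eq:K}, the kernel $K_L$ has zero mean in $x$, and the pair operator $K_L(\xi-\xi')\cdot(\nabla_\xi-\nabla_{\xi'})$ is skew-symmetric for the product measure. Hence, in the two interaction integrals, all terms with three factors $\sqrt N$ vanish, and so do those with two such factors, except
\[\iint\la\mathsf a_{z'}G,K_L(\xi-\xi')\cdot\nabla_\xi\mathsf a_zF\ra\,d\nu\,d\nu=\la G,\Tc F\ra,\]
where we integrated by parts against $\gamma$. The terms with no factor $\sqrt N$ give $\lambda\Bc$. Among those with one factor, the ones that raise the degree give $\e\Sc$, and the others give $-\e\Sc^*$ by skew-symmetry of the pair operator. The first integral gives $\Lc_0$. The operator $T(k)$ is skew-adjoint because $K$ is real and odd and $(y-y')\cdot\hat K^y(k,y-y')=0$.

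These manipulations are licit: for $F\in\Cc$ and fixed $N,L$, any fixed Sobolev norm in the positions of $F_n$ or $\Lc_0F_n$ is at most $C^{n+1}/\sqrt{n!}$. The last assertion follows by duality, since $\Lc$ is skew-adjoint with core $\Cc$.
\end{proof}

\subsection{Weighted Sobolev spaces}
On $\Hc_n$, let $\nabla=(\nabla_0,\ldots,\nabla_n)$. No velocity derivative is included. The adjoint of $\nabla_i$ is $\nabla_i^*=-\nabla_i+\beta(0,y_i)$. We set
\[\|h\|_s^2:=\sum_{j=0}^s\|\nabla^jh\|^2,\qquad E_s(h):=\sum_{j=0}^s(n+1)^{s-j}\|\nabla^jh\|^2,\qquad\Nc:=n+1+\nabla^*\cdot\nabla,\]
and we write $H^s$ for the corresponding space and $E_s(\cdot,\cdot)$ for the sesquilinear form. For fixed $n$, the norms $\|h\|_s$ and $\|\Nc^{s/2}h\|$ are equivalent and $\nabla^*:H^{s+1}\to H^s$ is bounded, as one sees in the Fourier--Hermite basis. As $\nabla^*\cdot\nabla$ commutes with $\nabla_x$ and $[\nabla_y,\nabla^*\cdot\nabla]=\beta\nabla_y$, an induction gives
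\begin{equation}\label{eq:NE}
\|\Nc^{s/2}h\|^2\lesssim_sE_s(h),\qquad E_s(h,\nabla^*\cdot\nabla h)\ge0,
\end{equation}
uniformly in $n$. For an admissible symbol we also have, uniformly in $n$,
\begin{equation}\label{eq:Cbound}
\|\Nc^3C[a]h\|\lesssim\|\Nc^{9/2}h\|,\qquad\|\Nc^{-3/2}C[a]h\|\lesssim\|h\|.
\end{equation}
Indeed, $C_i[a]$ commutes with the part of $\Nc$ acting on particles other than $i$ and $n+1$. The bounds $\|\Nc^3C_i[a]h\|\lesssim\|\Nc^{7/2}h\|$ and $\|C_i[a]^*h\|\lesssim\|\Nc^{1/2}h\|$ thus reduce to Leibniz' rule for two particles, and the sum over $i$ costs a factor $n+1\le\Nc$.

\subsection{A priori flux estimate}
We measure velocity averages by
\[\Gamma_j:=|D_j|^{\frac12}\Pi_j,\qquad[F]^2:=\sum_{n\ge1}\sum_{j=1}^n\|\Nc^{-3}\Gamma_jF_n\|^2.\]
With $\kappa^\flat:=|k|^{-1/2}\kappa$, we have $C[\kappa]=\Gamma_{n+1}C[\kappa^\flat]$ on $\Hc_n$. Hence, by~\eqref{eq:Cbound}, for $h\in\Sym\Hc_n$ and uniformly in $n$,
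\begin{equation}\label{eq:Sflux}
|\la F,\Sc h\ra|=\sqrt{n+1}\,|\la\Gamma_{n+1}F_{n+1},C[\kappa^\flat]h\ra|\lesssim[F]\,\|\Nc^{9/2}h\|.
\end{equation}
The trivial bound is $[F]\lesssim\|F\|$. The next lemma improves it by a factor $\e$ on the kinetic timescale.

\begin{lem}[Flux estimate]\label{lem:flux}
If $\beta$ is small enough, then for all $F$ in the domain of $\Lc$,
\begin{equation}\label{eq:flux}
[F]^2\lesssim\|F\|\|\Lc F\|+\lambda\|F\|^2,\qquad\int_0^N[e^{-t\Lc}F]^2dt\lesssim\|F\|^2.
\end{equation}
\end{lem}

\begin{proof}
Identify $\Ld^2(\mu)$ with $\Ld^2(dv)$ through multiplication by $\sqrt\mu$. On the Fourier mode $e^{ip\cdot x}$ with $p\ne0$, define the one-particle operators
\[\theta:=-i\tfrac p{|p|}\cdot\nabla_v,\qquad J:=\arctan\theta,\qquad Y:=|p|^{\frac12}\la\theta\ra^{-1},\]
and set $J=Y=0$ for $p=0$. On $\Hc_n$, let $\mathcal J:=\sum_{j=1}^nJ_j$, and define
\[Q:=\Nc^{-6}\mathcal J,\qquad\Phi^2:=\sum_{n\ge1}\sum_{j=1}^n\|\Nc^{-3}Y_jF_n\|^2.\]
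The operators $\Nc,J_j,Y_l$ all commute, $\|\mathcal J\|\le\frac\pi2n$, and $Q$ is bounded and self-adjoint. Since $\|\Pi\la\theta\ra\|\le\|\sqrt\mu\|_{H^1}$, we have
\begin{equation}\label{eq:GY}
\|\Gamma_jh\|\lesssim\|Y_jh\|,\qquad\text{hence}\qquad[F]\lesssim\Phi.
\end{equation}
For $F\in\Cc$ we compute $2\Re\la QF,\Lc F\ra$, treating the terms of~\eqref{eq:hier} in turn.

\step1 Streaming.\\
We have $[J,ip\cdot v]=Y^2$, and $\Nc$ commutes with $\Lc_0$. Therefore $2\Re\la QF,\Lc_0F\ra=\Phi^2$.

\step2 Collective term.\\
Write $T(D)\Pi=YRY$, with the skew-adjoint operator $R:=|p|^{-1}T(p)\la\theta\ra\Pi\la\theta\ra$. Apply a fixed number of operators $-\triangle_y+\beta y\cdot\nabla_y$, in either variable, to the kernel $\beta y\cdot\hat K^y(-p,y-y')$ of $T(p)$. For $\beta\le1$ the result is bounded by $C\beta|p|\la y\ra\la(\beta y,\beta y')\ra^C$, so its norm in $\Ld^2(\gamma\otimes\gamma)$ is at most $C\sqrt\beta|p|$. Consequently
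\[\|\operatorname{ad}_\Nc^l(R_j)\|\le C\sqrt\beta,\qquad0\le l\le3,\]
where in this step $C$ is independent of $\beta$ and $n$. From $\Nc^3R_j\Nc^{-3}=\sum_{l=0}^3\binom3l\operatorname{ad}^l_\Nc(R_j)\Nc^{-l}$ and its adjoint, we get
\[\|\Nc^{\pm3}R_j\Nc^{\mp3}-R_j\|\le\tfrac{C\sqrt\beta}{n+1}.\]
It follows that
\[\Nc^3[Q,R_j]\Nc^3=[J_j,\Nc^{-3}R_j\Nc^3]+(\Nc^{-3}R_j\Nc^3-\Nc^3R_j\Nc^{-3})\mathcal J\]
has norm at most $C\sqrt\beta$. As $[Q,\Tc]=\sum_jY_j[Q,R_j]Y_j$, we conclude that $|2\Re\la QF,\Tc F\ra|\le C\sqrt\beta\,\Phi^2$.

\step3 Interaction terms.\\
By~\eqref{eq:Cbound}, the identity in~\eqref{eq:Sflux}, and~\eqref{eq:GY},
\begin{align*}
|\la F_{n+1},\Sc QF_n\ra|&\lesssim\sqrt{n+1}\,\|\Nc^{-3}Y_{n+1}F_{n+1}\|\,\|\Nc^{9/2}QF_n\|,\\
|\la QF_{n+1},\Sc F_n\ra|&\lesssim\sqrt{n+1}\,\|\Nc^{-3}Y_{n+1}F_{n+1}\|\,(n+1)\|\Nc^{-3}C[\kappa^\flat]F_n\|.
\end{align*}
Both right-hand sides are $\lesssim\sqrt{n+1}\|\Nc^{-3}Y_{n+1}F_{n+1}\|\|F_n\|$. Summing over $n$ gives $|\la QF,(\Sc-\Sc^*)F\ra|\lesssim\Phi\|F\|$. Finally, $\|\Bc h\|\lesssim\|\Nc^{5/2}h\|$, so $\Bc Q$ is bounded.

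\step4 Conclusion.\\
For small $\beta$, the previous steps and Young's inequality yield
\[[F]^2\le C\Re\la QF,\Lc F\ra+C'\lambda\|F\|^2.\]
This extends from the core to the domain of $\Lc$ and implies the first estimate. For the second, apply it to $e^{t\Lc}F$ and integrate over $-N\le t\le0$. The first term on the right is then the time derivative of a quantity bounded by $C\|Q\|\|F\|^2$.
\end{proof}

\section{Large box: thermalization}
This section contains the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:relax}. All limits and $o(\cdot)$ symbols refer to $N,L\uparrow\infty$, the other parameters being fixed.

\subsection{The Lenard--Balescu operator}
As $\hat\mu$ decays rapidly, $|g|+|\nabla_vg|\lesssim|k|^{-1}$. We have seen that $\|T(k)\|\le C\sqrt\beta|k|$, and we choose $\beta_0$ so that Lemma~\ref{lem:flux} holds and $\|T(k)\|\int_0^\infty|\hat\mu(tk)|dt\le\frac12$. In particular $\|gT\|\le\frac12$. Moreover, $T(k)$ maps $\Ld^2(\gamma)$ to $H^s(\gamma)\cap\Ld^\infty$ with norm $\lesssim_s|k|$. The identity
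\begin{equation}\label{eq:dress}
\tilde\kappa=\kappa+gT\tilde\kappa
\end{equation}
then shows that $|k|^{-1}\tilde\kappa$ and $|k|^{-1}\nabla_v\tilde\kappa$ are admissible. So are $g\tilde\kappa$ and
\[b:=(2\Re g)^{\frac12}\tilde\kappa.\]

Let $A_L$ be defined by~\eqref{eq:A} with the integral replaced by $L^{-d}\sum_{k\in\Lambda}$. All $y$-derivatives of $A_L$ and $\nabla_vA_L$ are $O(\la y\ra^{-M})$ uniformly in $v,L$, and $A_L(0,\cdot)\to A(0,\cdot)$ with all derivatives. Changing $k$ into $-k$ conjugates all symbols, so $A_L$ and $K[b]$ are real. By~\eqref{eq:dress},
\[g\la\kappa_a,\tilde\kappa_{a'}\ra=g\la\tilde\kappa_a,\tilde\kappa_{a'}\ra-|g|^2\la T\tilde\kappa_a,\tilde\kappa_{a'}\ra,\]
and the last matrix is anti-Hermitian. This gives the fluctuation-dissipation relation
\begin{equation}\label{eq:FD}
A_L+A_L^T=\int K[b]\otimes K[b]\;dx'\,\gamma(y')dy'.
\end{equation}
In the same way, $e\cdot Ae=(2\pi)^{-d}\int\Re g\,\|e\cdot\tilde\kappa\|^2dk$, which vanishes only if $e\cdot K\equiv0$. This proves the last assertion of Theorem~\ref{th:main}.

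On $\Hc_n$, define
\[\Sigma:=\sum_{i=0}^n\nabla_i^*\cdot A_L(v_i,y_i)\nabla_i.\]
By~\eqref{eq:FD}, the $\Ld^2$ norm dissipated by $\Sigma$ equals the norm created by the $C_i[b]$. For derivatives, this balance holds up to an error that is uniform in $n$.

\begin{lem}\label{lem:diss}
For all $q\ge0$ and $h\in H^{q+2}$, uniformly in $n$,
\[\sum_{i=0}^nE_q(C_i[b]h)-2\Re E_q(h,\Sigma h)\lesssim_qE_q(h).\]
\end{lem}

\begin{proof}
We split the proof into two steps.

\step1 One particle.\\
Write $B:=K[b](v;\xi,\xi')$. We claim that for a function $f(\xi)$ and $j\ge1$,
\begin{equation}\label{eq:one}
\|\nabla_{\xi,\xi'}^j(B\cdot\nabla f)\|^2-2\Re\la\nabla^jf,\nabla^j\nabla^*\cdot A_L\nabla f\ra\lesssim_j\|f\|_j^2,
\end{equation}
while for $j=0$ the left-hand side vanishes by~\eqref{eq:FD}. This is a classical cancellation for degenerate parabolic equations, cf.~\cite{KR}. Terms containing a derivative in $\xi'$ are $O(\|f\|_j^2)$. For a derivative $\partial^\alpha$ of order $j$ in $\xi$, set $f_l:=\partial^{\alpha-e_l}f$. Leibniz' rule gives, up to $O(\|f\|_j^2)$,
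\begin{align*}
\|\partial^\alpha(B\cdot\nabla f)\|^2&\equiv\|B\cdot\nabla\partial^\alpha f\|^2+2\Re\sum_l\alpha_l\la B\cdot\nabla\partial^\alpha f,\partial_lB\cdot\nabla f_l\ra,\\
\la\partial^\alpha f,\partial^\alpha\nabla^*\cdot A_L\nabla f\ra&\equiv\la\nabla\partial^\alpha f,A_L\nabla\partial^\alpha f\ra+\sum_l\alpha_l\la\nabla\partial^\alpha f,\partial_lA_L\nabla f_l\ra.
\end{align*}
Here the products of $j+1$ derivatives of $f$ with at most $j-1$ derivatives have been integrated by parts once. The leading terms cancel in~\eqref{eq:one}, by~\eqref{eq:FD}. What remains is $2\Re\sum_l\alpha_l\la\partial^\alpha f,\nabla^*\cdot G_l\nabla f_l\ra$, where
\[G_l:=\int B\otimes\partial_lB\,dx'\gamma(y')dy'-\partial_lA_L.\]
Differentiating~\eqref{eq:FD} shows that $G_l$ is antisymmetric. Thus $\nabla^*\cdot G_l\nabla$ is a first-order operator, with bounded coefficients thanks to the decay in $y$, and~\eqref{eq:one} follows.

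\step2 Summation over particles.\\
Set $d_j:=\|\nabla^jh\|^2$. For each $i$, split $\nabla^j$ into $j'$ derivatives in $(\xi_i,\xi_{n+1})$ and $j-j'$ derivatives $\nabla'$ in the other positions, and apply Step~1 to $f=(\nabla')^{j-j'}h$. The case $j'=0$ contributes nothing. For $j'\ge1$ we have $\sum_i\|\nabla_i^{j'}(\nabla')^{j-j'}h\|^2\le d_j$. Hence
\[\sum_i\|\nabla^jC_i[b]h\|^2-2\Re\la\nabla^jh,\nabla^j\Sigma h\ra\lesssim_jd_j+(n+1)\sum_{l<j}d_l.\]
Multiplied by $(n+1)^{q-j}$, the right-hand side is $\lesssim E_q(h)$. It remains to account for the weight $(n+2)^{q-j}$ on $\Hc_{n+1}$. For $j<q$ it exceeds $(n+1)^{q-j}$ by $O((n+1)^{q-j-1})$, and $\sum_i\|\nabla^jC_i[b]h\|^2\lesssim\sum_{l\le j+1}d_l$. This contribution is again $\lesssim E_q(h)$.
\end{proof}

\subsection{Tree expansion and absence of echoes}
In order to treat several times at once, we let functions take values in $\mathbb C^\ell$. Fix $\varphi\in C_c^\infty(\R^{d+m})^\ell$ and a multiplication operator
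\[Z:=\zeta+V(\xi_0),\qquad V\in C_b^\infty(\R^{d+m})^{\ell\times\ell},\qquad\zeta\ge\|V\|_\infty+1.\]
We shall approximate $(Z-N\Lc)^{-1}\varphi$. For $0<\eta\le1$, set $\Sigma^\eta:=\Sigma+\eta\nabla^*\cdot\nabla$. This regularization only enters the approximate solution, not the dynamics. For fixed velocities and $\Im\sigma\ge0$, consider the resolvent acting on functions of $\xi_0,\ldots,\xi_n$,
\[\rho_n(\sigma):=(Z+\Sigma^\eta-i\sigma)^{-1}.\]
The form of $Z+\Sigma^\eta$ is coercive on $\Ld^2$. In the scalar product of $H^s$ it is bounded by $C\|h\|_{s+1}^2$, and its real part is at least $\frac\eta2\|h\|_{s+1}^2-C\|h\|^2$. Taking real and imaginary parts in the resolvent equation, we get
\begin{equation}\label{eq:res}
\|\rho_n(\sigma)\|_{H^s\to H^s}+\|\nabla_v\rho_n(\sigma)\|_{H^{s+2}\to H^s}\lesssim\la\sigma\ra^{-1},
\end{equation}
uniformly in the velocities. In this subsection constants may depend on $n,s,\eta,Z,\varphi$.

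A \emph{tree} is a map $\pi:\{1,\ldots,n\}\to\{0,\ldots,n-1\}$ with $\pi(j)<j$, and we call $\pi(j)$ the parent of $j$. For $k\in\Lambda^n$, define
\[\Omega_j:=\sum_{i=1}^jk_i\cdot(v_i-v_{\pi(i)}),\qquad c_j:=e^{ik_j\cdot(x_j-x_{\pi(j)})}\,\tilde\kappa(k_j,v_{\pi(j)},y_{\pi(j)})(y_j)\cdot\nabla_{\pi(j)}.\]
Call $k$ \emph{good} if $(\log N)^{-1}\le|k_j|\le\log N$ and $|k_i\wedge k_j|\ge(\log N)^{-1}$ for all $j$ and all $i\ne j$. We set $u_0:=\rho_0(0)\varphi$ and
\begin{equation}\label{eq:tree}
u_{\pi,k}:=\e^{-n}\rho_n(\tfrac{\Omega_n}\lambda)c_n\cdots\rho_1(\tfrac{\Omega_1}\lambda)c_1u_0,\qquad u_n:=\sum_\pi L^{-nd}\sum_{k\text{ good}}u_{\pi,k}.
\end{equation}
We write $o_\Gamma(\e)$ for any sum $\sum_{j=1}^n\Gamma_jw_j$ with $\|w_j\|_s=o(\e)$ for all $s$. Other $O$ and $o$ symbols applied to kernels are also meant in every $H^s$.

\begin{lem}[Absence of echoes]\label{lem:echo}
For each fixed $n\ge1$, the following hold.
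\begin{enumerate}[(i)]
\item $u_n=O(1)$ and $(\lambda(Z+\Sigma^\eta)-\Lc_0)u_n=\e C[\tilde\kappa]u_{n-1}+o_\Gamma(\e)$.
\item $\Pi_ju_n=o(\e)$ for $1\le j<n$.
\item $\Pi_nu_n=\e C[g\tilde\kappa]u_{n-1}+o(\e)$.
\item Let $0\le i<l\le n$ and $P=L^{-d}\sum_{q\in\Lambda}e^{iq\cdot(x_l-x_i)}P_q$, where $P_q$ depends only on the variables $y$ and $v$, and all its $y$-derivatives are $O(\la q\ra^{-M})$. Then $P\nabla^ju_n=o(1)$ for all $j\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $\lessapprox$ for $\lesssim$ up to a power of $\log N$, and split the proof into six steps.

\step1 Proof of~(i).\\
The function $u_{\pi,k}$ is a plane wave in $x_1,\ldots,x_n$ with momenta $p_j=k_j-\sum_{\pi(i)=j}k_i$, and $\Lc_0$ acts on it as multiplication by $i\sum_jp_j\cdot v_j=i\Omega_n$. Let $|\cdot|_s$ be the $H^s$ norm at fixed velocities, with the normalized Lebesgue measure in $x_1,\ldots,x_n$. As $k\mapsto p$ is injective, the tree $\pi$ contributes to $u_n$ a term with squared norm
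\[L^{-nd}\sum_{k\text{ good}}\int|u_{\pi,k}|_s^2\,d\mu^{\otimes n}.\]
Set $r(\sigma):=(\lambda+|\sigma|)^{-1}$. By~\eqref{eq:res},
\begin{equation}\label{eq:point}
|u_{\pi,k}|_s\lesssim\Psi(k)\,\e^n\prod_{j=1}^nr(\Omega_j),\qquad\Psi(k):=\prod_{j=1}^n|k_j|\la k_j\ra^{-M}.
\end{equation}
The frequency $\Omega_j$ depends only on $v_1,\ldots,v_j$, and for any $h\ge0$,
\begin{equation}\label{eq:int}
\int h(\Omega_j)\la v_j\ra^{-d}dv_j\lesssim|k_j|^{-1}\int_\R h.
\end{equation}
We always integrate in the order $v_n,\ldots,v_1$. Since $\lambda\int r^2=2$, this gives $u_n=O(1)$.

By construction, the error in the equation for $u_n$ is $-\e$ times the part of $C[\tilde\kappa]u_{n-1}$ for which $(k_1,\ldots,k_n)$ is not good. This part is independent of $v_n$, so it can be written as $\Gamma_nw$, with
\begin{equation}\label{eq:bad}
\|w\|_s^2\lesssim L^{-nd}\sum_{k\text{ not good}}\la k\ra^{-M}=o(1).
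\end{equation}
For the last equality, replace $\log N$ by a large constant in the definition of good vectors, pass to the limit in the Riemann sum, and use that collinear pairs have measure zero as $d\ge2$.

\step2 Proof of~(ii) when $j$ has a child.\\
We shall use the elementary bound
\begin{equation}\label{eq:rr}
(r*r)(\sigma)\lesssim r(\sigma)\log(2+|\sigma|/\lambda)\lesssim\lambda^{-1}.
\end{equation}
Let $l$ be the first child of $j$. Changing $v_j$ into $v_j+w$ adds $q_i\cdot w$ to $\Omega_i$, for some vectors $q_i$ with $q_j=k_j$ and $q_l=k_j-k_l$. Bound $|\Pi_ju_{\pi,k}|_s^2$ by a double integral over $v_j$ and $v_j+w$, and use~\eqref{eq:point} and $\mu(v_j)\mu(v_j+w)\lesssim\la v_j\ra^{-M}\la w\ra^{-M}$. Integrating at fixed $w$ with~\eqref{eq:int}, we obtain for good $k$,
\[\int|\Pi_ju_{\pi,k}|_s^2\,d\mu^{\otimes n}\lessapprox\Psi(k)^2\lambda^n\int\prod_{i=1}^n(r*r)(q_i\cdot w)\,\la w\ra^{-M}dw.\]
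We bound the factors with $i\ne j,l$ by $C\lambda^{-1}$. As $|q_j\wedge q_l|\ge(\log N)^{-1}$, we may take $q_j\cdot w$ and $q_l\cdot w$ as two of the integration variables, and the remaining integral is $\lessapprox1$. Therefore
\begin{equation}\label{eq:echo}
\int|\Pi_ju_{\pi,k}|_s^2\,d\mu^{\otimes n}\lessapprox\Psi(k)^2\lambda^2.
\end{equation}
After summation over $k$ this is $o(\e^2)$.

\step3 A cancellation.\\
Let $h(\sigma,v)$ be a Hilbert-valued function, holomorphic in $\sigma$ near $\{\Im\sigma\ge0\}$ and $O(|\sigma|^{-2})$ at infinity in this half-plane. Assume $|h|+|\nabla_vh|\le r(\sigma)h_0(\sigma)$ for real $\sigma$. We claim that for $k\ne0$ and $c\in\R$,
\begin{equation}\label{eq:cancel}
\Big|\int h(k\cdot v+c,v)\mu(v)dv\Big|\lesssim(|k|^{-1}+|k|^{-2})\int_\R h_0(\sigma)\frac{d\sigma}{\la\sigma\ra}.
\end{equation}
Write $v=v_*+\sigma k/|k|^2$ with $k\cdot v_*+c=0$. By Cauchy's theorem $\int h(\sigma,v_*)d\sigma=0$, so we may subtract $h(\sigma,v_*)\mu(v_*)$ from the integrand. The difference is
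\[\lesssim\min(1,|\sigma|/|k|)\,r(\sigma)h_0(\sigma)\la v_\bot\ra^{-d},\]
where $v_\bot$ is the component of $v$ orthogonal to $k$. This proves~\eqref{eq:cancel}.

\step4 Proof of~(ii) when $j$ has no child.\\
For $i>j$, the difference $\Theta_i:=\Omega_i-\Omega_j$ is now independent of $v_j$. View $u_{\pi,k}$ as a function of $\sigma=\Omega_j$ and of the variable $v_j$ in the coefficients of $\Sigma$. Since $j<n$, at least two resolvents depend on $\sigma$. Thus~\eqref{eq:res} and~\eqref{eq:cancel} apply and give
\[|\Pi_ju_{\pi,k}|_s\lessapprox\Psi(k)\,\e^n\prod_{i<j}r(\Omega_i)\int\prod_{i>j}r(\sigma+\Theta_i)\frac{d\sigma}{\la\sigma\ra}.\]
Squaring and integrating over the other velocities, we find
\[\int|\Pi_ju_{\pi,k}|_s^2\,d\mu^{\otimes n}\lessapprox\Psi(k)^2\lambda^{n-j+1}\iint(r*r)(\sigma-\sigma')^{n-j}\frac{d\sigma\,d\sigma'}{\la\sigma\ra\la\sigma'\ra}.\]
Bound all but one of the $n-j$ factors by $C\lambda^{-1}$. By~\eqref{eq:rr} the remaining double integral is $\lessapprox1$, and we recover~\eqref{eq:echo}. This completes the proof of~(ii).

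\step5 Proof of~(iii).\\
In~\eqref{eq:tree}, only the last resolvent depends on $v_n$. Decompose it as
\[\rho_n(\sigma)=(1-i\sigma)^{-1}+(1-i\sigma)^{-1}\rho_n(\sigma)(1-Z-\Sigma^\eta).\]
The contribution of the second term to $\e^{-1}\rho_n(\Omega_n/\lambda)$ is $O(\e\lambda r(\Omega_n)^2)$ as an operator $H^{s+4}\to H^s$, and so is its velocity gradient at fixed $\Omega_n$. By~\eqref{eq:cancel}, its average over $v_n$ is $\lessapprox\e\lambda$. The average of the contribution of the first term is
\[\e\int_0^\infty e^{-(\lambda-i\Omega_{n-1})t}\Big(\int e^{itk_n\cdot(v'-v_{\pi(n)})}\mu(v')dv'\Big)dt=\e g(k_n,v_{\pi(n)})+O\Big(\e\frac{\lambda+|\Omega_{n-1}|}{|k_n|^2}\Big).\]
If $n=1$, then $\Omega_0=0$. If $n\ge2$, the factor $\lambda+|\Omega_{n-1}|$ cancels $r(\Omega_{n-1})$ in~\eqref{eq:point}. In both cases the error has norm $\lessapprox\e^2$. The main term is $\e C[g\tilde\kappa]u_{n-1}$ restricted to good $k$, and the restriction is removed as in~\eqref{eq:bad}.

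\step6 Proof of~(iv).\\
By Leibniz' rule it suffices to estimate the $\Ld^2$ norm. Let $h=\nabla^ju_n$, and let $h'$ be its restriction, in the Fourier variables $p_1,\ldots,p_n$, to the set
\[\Big|\sum_ap_a\cdot v_a\Big|\le\lambda^{\frac12},\qquad|v_l-v_i|\ge\lambda^{\frac14}.\]
When the first condition fails, the integral over $v_n$ in Step~1 gains a factor $\lambda^{1/2}$. When the second fails, the integral over $v_l$ gains $\lambda^{(d-1)/4}$. Hence $\|h-h'\|=o(1)$, and as $P$ is bounded it remains to estimate $Ph'$.

Multiplication by $e^{iq\cdot(x_l-x_i)}$ shifts $\sum_ap_a\cdot v_a$ by $q\cdot(v_l-v_i)$. For given velocities, the vectors $q$ contributing to a given Fourier coefficient of $Ph'$ thus lie in a slab of width at most $2\lambda^{1/4}$. On any such slab, $L^{-d}\sum_q\la q\ra^{-M}\lesssim\lambda^{1/4}+L^{-1}$. The Cauchy--Schwarz inequality in $q$ gives $\|Ph'\|^2\lesssim(\lambda^{1/4}+L^{-1})\|h\|^2=o(1)$.
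\end{proof}

We now symmetrize, setting $U_n:=\sqrt{n!}\,\Sym u_n$. For $n\ge1$, items~(i)--(iii) yield
\begin{align}
(\lambda(Z+\Sigma^\eta)-\Lc_0)U_n&=\e\Sc[\tilde\kappa]U_{n-1}+o_\Gamma(\e),\label{eq:U1}\\
\sqrt n\,\Pi_nU_n&=\e C[g\tilde\kappa]U_{n-1}+o(\e),\label{eq:U2}\\
\Tc U_n&=\e(\Sc[\tilde\kappa]-\Sc)U_{n-1}+o_\Gamma(\e).\label{eq:U3}
\end{align}
In~\eqref{eq:U2}, only the permutations that fix $n$ contribute. In~\eqref{eq:U3}, we used~\eqref{eq:dress} and wrote $T(D_j)\Pi_j=\Gamma_j|D_j|^{-1/2}T(D_j)\Pi_j$, where $|D_j|^{-1/2}T(D_j)$ is bounded on $H^s$.

Next, $\Sc^*U_{n+1}=\sqrt{n+1}\,C[\kappa]^*\Pi_{n+1}U_{n+1}$. By definition of $A_L$, we have $\sum_iC_i[\kappa]^*C_i[g\tilde\kappa]=\Sigma$. For $i\ne l$, the operator $C_i[\kappa]^*C_l[g\tilde\kappa]$ has the form $\nabla_i^*\cdot P\nabla_l$, with $P$ as in item~(iv). The coefficients of $\Bc$ are also of this type. Hence, for $n\ge0$,
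\begin{equation}\label{eq:U4}
\Sc^*U_{n+1}=\e\Sigma U_n+o(\e),\qquad\Bc U_n=o(1).
\end{equation}

\subsection{Convergence of resolvents}
The constants in Lemma~\ref{lem:echo} depend on $n$ and $\eta$ in an uncontrolled way. In the limit we can do better.

\begin{lem}[Non-explosion]\label{lem:nonexp}
There is $\zeta_0$, depending on $V$ only through $\|V\|_{C^{11}}$, such that for all $\zeta\ge\zeta_0$, $n_0\ge1$, and $0<\eta\le1$,
\[\limsup\sum_{n=0}^{n_0}E_{11}(U_n)\le E_{11}(\varphi).\]
\end{lem}

\begin{proof}
Write $E=E_{11}$. We apply $\lambda^{-1}\Re E(U_n,\cdot)$ to~\eqref{eq:U1}. The term $\Lc_0$ drops out. As $\Pi_jU_n=O(\e)$ by~\eqref{eq:U2}, the remainder contributes $o(1)$. Since $C[\tilde\kappa]U_{n-1}$ is independent of $v_n$, we also get from~\eqref{eq:U2},
\begin{align*}
\e^{-1}\Re E(U_n,\Sc[\tilde\kappa]U_{n-1})&=\sum_{i,l}\Re E(C_i[g\tilde\kappa]U_{n-1},C_l[\tilde\kappa]U_{n-1})+o(1)\\
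&=\frac12\sum_iE(C_i[b]U_{n-1})+o(1).
\end{align*}
Indeed, after integration over $z_n$, the terms with $i\ne l$ are finite sums of expressions $\la\partial^\alpha U_{n-1},P\partial^{\alpha'}U_{n-1}\ra$, which are $o(1)$ by Lemma~\ref{lem:echo}(iv). For $i=l$ we used that the multiplier $g(D_n,v_i)$ commutes with $\nabla$. Summing over $1\le n\le n_0$ and adding the equation $(Z+\Sigma^\eta)U_0=\varphi$, we obtain
\[\sum_{n=0}^{n_0}\Re E(U_n,(Z+\Sigma^\eta)U_n)\le\Re E(U_0,\varphi)+\frac12\sum_{n=0}^{n_0}\sum_iE(C_i[b]U_n)+o(1).\]
Now $\Re E(h,Zh)\ge(\zeta-C\|V\|_{C^{11}})E(h)$ uniformly in $n$. By~\eqref{eq:NE} and Lemma~\ref{lem:diss}, for $\zeta$ large enough we deduce $\sum_nE(U_n)\le E(U_0)^{1/2}E(\varphi)^{1/2}+o(1)$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:res}
For $\zeta\ge\zeta_0$ and $\psi\in\Hc_0$, with a constant independent of $\eta$,
\[\limsup\big|\la\psi,(Z-N\Lc)^{-1}\varphi\ra-\la\psi,(Z+\Sigma^\eta)^{-1}\varphi\ra_{\Hc_0}\big|\lesssim\eta\|\psi\|.\]
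\end{prop}

\begin{proof}
Let $\|\psi\|=1$ and $U:=(U_0,\ldots,U_{n_0},0,\ldots)$. By Lemma~\ref{lem:hier}, $U$ belongs to the domain of $\Lc$. Insert~\eqref{eq:U1}, \eqref{eq:U3}, and~\eqref{eq:U4} into~\eqref{eq:hier}. In each degree $1\le n\le n_0$ the creation terms cancel, and for $n<n_0$ the term $\e\Sc^*U_{n+1}$ cancels $-\lambda\Sigma U_n$. We are left with
\[(\lambda Z-\Lc)U-\lambda\varphi=-\lambda\eta\nabla^*\cdot\nabla U-\lambda\Sigma U_{n_0}-\e\Sc U_{n_0}+o_\Gamma(\e)+o(\lambda).\]
We test this identity with $NF$, where $F:=(Z^*+N\Lc)^{-1}\psi$. The left-hand side becomes $\la\psi,U_0\ra-\la\psi,(Z-N\Lc)^{-1}\varphi\ra$. As $\|F\|\le1$ and $\|\Lc F\|\lesssim\lambda$, Lemma~\ref{lem:flux} gives $[F]\lesssim\e$. Hence $N\la F,o_\Gamma(\e)\ra=o(1)$, and by~\eqref{eq:Sflux},
\[N\e|\la F,\Sc U_{n_0}\ra|\lesssim\|\Nc^5U_{n_0}\|.\]
Since also $\|\Sigma h\|\lesssim\|\Nc^2h\|$ uniformly in $n$, the quantity to be estimated is at most
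\[C\eta\|\Nc U\|+C\|\Nc^5U_{n_0}\|+o(1),\]
with $C$ independent of $n_0$ and $\eta$. By~\eqref{eq:NE}, Lemma~\ref{lem:nonexp}, and the inequality $E_{10}\le E_{11}/(n_0+1)$ on $\Hc_{n_0}$, its upper limit is $\lesssim\eta+n_0^{-1/2}$. It remains to let $n_0\uparrow\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
By approximation in $\Ld^1$, we may assume $f^\circ\in C_c^\infty$. The initial law then has the bounded density $\psi=f^\circ/\gamma\in\Hc_0$ with respect to $\Pm$.

\step1 Tightness.\\
Let $\chi\in C_c^\infty(\R^{d+m})$ be real and $0<\tau\le1$. We show that
\begin{equation}\label{eq:kolm}
\|I\|_{\Ld^4(\Pm)}^4\lesssim_\chi\tau^2,\qquad I:=e^{N\tau\Lc}\chi-\chi.
\end{equation}
Set $\sigma:=\lambda/\tau$ and $g_\sigma(k):=\int(\sigma-ik\cdot v)^{-1}\mu(v)dv$, so that $|g_\sigma(k)|\le\int_0^\infty|\hat\mu(tk)|dt$. The equation $(\sigma-\Lc_0-\Tc)w=\e\Sc\chi$ in $\Hc_1$ has the explicit solution
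\[w=\e L^{-d}\sum_{k\in\Lambda}\frac{e^{ik\cdot(x_1-x_0)}}{\sigma-ik\cdot v_1}\,\big((1-g_\sigma T)^{-1}\kappa\big)(k,y_0)(y_1)\cdot\nabla\chi(\xi_0).\]
From this formula we read
\[\|w\|_s^2+\sup_{\xi_0}\|w(\xi_0,\cdot)\|^2_{\Ld^2(\nu)}\lesssim\tau,\qquad\|\Pi_1w\|_s\lesssim\e,\qquad\|w\|_\infty\lesssim\tau/\e.\]
Given $\xi_0$, the element of $\Ld^2(\Pm)$ with kernel $w$ is the compensated Poisson integral of $\e w$. Its fourth moment is $3(\int w^2d\nu)^2+\lambda\int w^4d\nu\lesssim\tau^2$. As it has compact support in $\xi_0$, its $\Ld^4(\Pm)$ norm is $\lesssim\sqrt\tau$.

By~\eqref{eq:hier}, we have $\Lc(\chi+w)=\sigma w+\e\Sc w+O(\lambda)$ in $\Ld^2(\Pm)$. Integrating in time gives $I=I'+I''$, with
\[I':=w-e^{N\tau\Lc}w+\sigma\int_0^{N\tau}e^{t\Lc}w\,dt,\qquad I'':=\e\int_0^{N\tau}e^{t\Lc}\Sc w\,dt+O(\tau).\]
By invariance of $\Pm$, we have $\|I'\|_{\Ld^4}\lesssim\sqrt\tau$. By duality, \eqref{eq:Sflux}, and the second estimate in~\eqref{eq:flux},
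\[\|I''\|_{\Ld^2}\lesssim\e\sqrt{N\tau}\,\|w\|_9+\tau\lesssim\tau.\]
Since $I$ is bounded, $|I|^4\lesssim|I'|^4+|I''|^2$, and~\eqref{eq:kolm} follows. By stationarity and Kolmogorov's criterion, $\chi(X_{N,L})$ is tight for every $\chi$. Hence $X_{N,L}$ is tight as a continuous process with values in the one-point compactification of $\R^{d+m}$.

\step2 Identification of the limit.\\
For $\chi_1,\ldots,\chi_\ell\in C_c^\infty(\R^{d+m})$, we have
\[\E\Big[\prod_{a=1}^\ell\chi_a\big(X_{N,L}(\tau_1+\ldots+\tau_a)\big)\Big]=\la\psi,e^{N\tau_1\Lc}\chi_1\cdots e^{N\tau_\ell\Lc}\chi_\ell\ra.\]
The Laplace transform of this function at $(\zeta_1,\ldots,\zeta_\ell)$ is $\la(\psi,0,\ldots,0),(Z-N\Lc)^{-1}\varphi\ra$, where
\[(Zw)^a:=\zeta_aw^a-\mathbf 1_{a<\ell}\,\chi_aw^{a+1},\qquad\varphi:=(0,\ldots,0,\chi_\ell).\]
Proposition~\ref{prop:res} applies when all $\zeta_a$ lie in $[\zeta,\zeta+1]$ with $\zeta$ large. Replacing $-N\Lc$ by $\Sigma^\eta$ gives the corresponding Laplace transform for the diffusion with generator $-\nabla^*\cdot(A_L(0,\cdot)+\eta)\nabla$.

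The generator $-\nabla^*\cdot A(0,\cdot)\nabla$ has coefficients in $C_b^\infty$, so its martingale problem is well posed and its paths do not explode. By stability of well-posed martingale problems under locally uniform convergence of the coefficients~\cite[Chapter~11]{SV}, the regularized diffusions converge to this one as $L\uparrow\infty$ and $\eta\downarrow0$. Any limit point of $X_{N,L}$ therefore has the same Laplace transforms as this diffusion on an open set, hence the same finite-dimensional distributions. As the limit paths stay in $\R^{d+m}$, the convergence holds in $C(\R^+;\R^{d+m})$.\qed

\subsection{Proof of Corollary~\ref{cor:relax}}
By translation invariance, the law of $y_0(\cdot)$ does not depend on the initial value of $x_0$. We may thus take $x_0$ uniform on $\T_L^d$ and work with the corresponding invariant probability measure. We may also assume that $\chi$ is real, that $\int\chi\gamma=0$, and, by approximation, that $y_0(0)$ has density $\psi\gamma$ with $\psi\in\Ld^2(\gamma)$.

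Let $c(t):=\la\chi,e^{t\Lc}\chi\ra=\int e^{it\sigma}d\mathfrak m(\sigma)$, where $\mathfrak m$ is the spectral measure. Average the rank-one operators $\la e^{t\Lc}\chi,\cdot\ra e^{t\Lc}\chi$ with the weight $t_*^{-1}e^{-t/t_*}dt$ on $\R^+$. Bounding the norm of the average by its Hilbert--Schmidt norm, we get
\[\frac1{t_*}\int_0^{t_*}|\la\psi,e^{t\Lc}\chi\ra|^2dt\le e\|\psi\|^2h(t_*)^{\frac12},\]
where
\[h(t_*):=\int_0^\infty\!\!\int_0^\infty|c(t_*(s-s'))|^2e^{-s-s'}ds\,ds'=\iint\frac{d\mathfrak m(\sigma)\,d\mathfrak m(\sigma')}{1+t_*^2(\sigma-\sigma')^2}.\]
The function $h$ is nonincreasing, so for any fixed $\tau$ we eventually have $h(t_*)\le h(N\tau)$. By Theorem~\ref{th:main}, $h(N\tau)$ converges to the same time integral for the $y$-component of the limit process. This component is an elliptic diffusion with smooth coefficients and invariant probability density $\gamma$, so it is mixing. The limit therefore tends to $0$ as $\tau\uparrow\infty$.\qed

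\section{Fixed box: failure of the Fokker--Planck description}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
A suitable kernel is $K=-\nabla^\bot W$, with $\hat W$ smooth, real, even, and supported near $\pm(1,0)$. The first coordinates of all particles move freely. Set $\theta_j:=x_0^1(0)-x_j^1(0)$ and $\sigma_j:=Nv_j^1$. The pairs $(\theta_j,\sigma_j)$ form a Poisson process with intensity $4\pi^2\mu_1(\sigma/N)\frac{d\theta}{2\pi}d\sigma$, where $\mu_1$ is the first marginal of $\mu$, and
\[X^2_{N,L}(\tau)-X^2_{N,L}(0)=\sum_j\int_0^\tau\sin(\theta_j-s\sigma_j)\,ds=\sum_j\frac{2\sin(\tau\sigma_j/2)}{\sigma_j}\sin\big(\theta_j-\tfrac12\tau\sigma_j\big).\]
The exponential formula for Poisson processes and dominated convergence give the stated limit, with
\[H(s)=\int_\R\Big(1-J_0\big(\tfrac{2s\sin(u/2)}u\big)\Big)du,\]
where $J_0$ is the Bessel function. The expansion of $H$ follows from $1-J_0(a)=\frac{a^2}4-\frac{a^4}{64}+O(a^6)$, since the second and fourth powers of $2\sin(u/2)/u$ have integrals $2\pi$ and $\frac{4\pi}3$. The limit law has variance $\pi\varrho\tau$, as kinetic theory predicts. Its fourth cumulant is $\frac\pi2\varrho\tau^3$, which is neither zero nor linear in $\tau$.
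\end{proof}

\end{document}
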